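\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{rien}[theorem]{}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\bb}{\mathfrak b}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[The second Betti number of the Milnor fiber]{The second Betti number of the Milnor fiber and non-isolated hypersurface singularities in $\C^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:(\C^3,0)\to(\C,0)$ be an irreducible holomorphic germ. We prove that the second Betti number of its Milnor fiber vanishes if and only if $f$ is an equisingular family of plane branches, and that this happens if and only if the boundary of the Milnor fiber has a free fundamental group. We also bound the second Betti number from below, sharply, by the jump of the multiplicity at the origin. The proofs rest on a Castelnuovo theorem for Milnor fibers of negative Euler characteristic.
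\end{abstract}
\maketitle

\section{Introduction}

Let $f:(\C^3,0)\to(\C,0)$ be a reduced holomorphic germ. Its singular locus $\Sigma(f)$ may be a curve. We attach to $f$ the following data:
\begin{itemize}
\item The Milnor fiber $F_t=f^{-1}(t)\cap\mathbb B^6_\epsilon$, where $0<|t|\ll\epsilon\ll1$, and its rational Betti numbers $b_1(F_t)$ and $b_2(F_t)$.
\item The boundary $L_t$ of $F_t$. By a theorem of F. Michel and A. Pichon \cite{MP}, it is a graph manifold (see also \cite{NS}).
\item The multiplicity $m$ of $f$ at $0$, and the largest multiplicity $m'$ of $f$ at the points of $f^{-1}(0)\setminus\{0\}$ close to $0$.
\end{itemize}

For an isolated singularity, two classical results detect a singular point topologically. The germ is smooth if and only if $b_2(F_t)=0$ (Milnor \cite{Mi}), and if and only if $L_t$ is simply connected (Mumford \cite{Mu}).

When $\Sigma(f)$ is a curve, the corresponding question is whether the origin differs from the other points of this curve. We call $f$ {\it equisingular} if, in suitable coordinates $(x,y,z)$, the germs $f_z=f(\cdot,\cdot,z)$ vanish at $(0,0)$ and have there a finite Milnor number independent of $z$. Smooth germs are equisingular. Our main result extends both criteria to all irreducible germs.

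\vskip.1in\noindent
{\bf Theorem \ref{main}.} {\it For an irreducible germ $f:(\C^3,0)\to(\C,0)$, the following are equivalent:
\begin{itemize}
\item[(i)] $f$ is equisingular.
\item[(ii)] $b_2(F_t)=0$.
\item[(iii)] The fundamental group of $L_t$ is free.
\end{itemize}}
\vskip.1in

No assumption is made on $\Sigma(f)$, on the transversal singularities or on the vertical monodromies. For a singular $f$, it is part of the conclusion that $\Sigma(f)$ is one smooth branch. We also obtain a quantitative statement.

\vskip.1in\noindent
{\bf Theorem \ref{mult}.} {\it If $f$ is irreducible and $m'<m$, then
$$b_2(F_t)\ \geq\ \max\{\,m-m',\ m/2\,\}.$$}

For every even $m\geq4$ there are germs with $b_2(F_t)=m-m'=m/2$ (Remark \ref{sharp}). Both theorems fail for reducible germs, and the analog of (ii) $\Rightarrow$ (i) fails in $\C^4$ (Remark \ref{red}).

The earlier homological criteria for equisingularity involve the first Betti number. L\^e and Massey \cite{LM} and Tib\u ar \cite{Ti} proved that $f$ is equisingular when $b_1(F_t)$ is the sum of the Milnor numbers of a nearby generic plane section of $f^{-1}(0)$. J. Fern\'andez de Bobadilla \cite{FB} conjectured that $f$ is equisingular when $b_2(F_t)=0$ {\it and} $b_1(F_t)$ is the sum of the transversal Milnor numbers of the branches of $\Sigma(f)$. This formulation is Massey's \cite{Ma}, and special cases are proved in \cite{HM}. For irreducible surfaces, Theorem \ref{main} shows that the hypothesis on $b_1$ can be dropped altogether. In two variables, the germs whose top Betti number vanishes were determined by Siersma \cite{Si}. L\^e's conjecture, for which we refer to \cite{PC}, has the same conclusion as our theorem, but its hypothesis concerns the link of $f^{-1}(0)$. We do not use it or address it.

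The proofs use two techniques. The first one (Sections \ref{free} and \ref{pencil}) applies to arbitrary germs, and gives a local version of Castelnuovo's theorem that a surface of negative Euler characteristic is ruled. For open algebraic surfaces, results of this kind are in \cite{GP}.

\vskip.1in\noindent
{\bf Theorem \ref{cast}.} {\it Let $\varphi:(\C^3,0)\to(\C,0)$ be a nonzero germ whose Milnor fiber has negative Euler characteristic. There is a pencil of surface germs, whose base locus is a branch of the singular locus of $\varphi^{-1}(0)_{\rm red}$, such that the Milnor fiber of $\varphi$ restricted to a general member is a disjoint union of discs.}
\vskip.1in

Here a minimal model and the orbifold Bogomolov--Miyaoka--Yau inequality show that all negative contributions to the Euler characteristic come from certain curves of the exceptional fiber. Each of these curves yields a pencil.

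The second technique (Sections \ref{secmult} and \ref{secmain}) identifies the pencil. Mumford's argument controls its multiple fibers, and A'Campo's formula produces arcs of small order. When $b_2(F_t)=0$, these arcs force the blow-up of the pencil to be a weighted blow-up of a smooth curve. Repeating the argument constructs a simultaneous resolution, one Newton pair at a time.

\section{The free curves and the clusters}\label{free}

In this section and the next, $\varphi$ is a nonzero element of the maximal ideal of $\OO=\OO_{\C^3,0}$, not necessarily reduced. We write $F$ for its Milnor fiber, $X$ for its reduced zero set, $\Sigma$ for the singular locus of $X$, and $B$ for a sufficiently small ball.

\begin{rien}\label{psi}{\bf Nearby cycles.}
A {\it modification} is a projective birational morphism $\pi:Y\to\operatorname{Spec}\OO$, with $Y$ normal, which is an isomorphism outside $\Sigma$. We use the same letters for the analytic representative over $B$. Put $Z=\pi^{-1}(0)$. For $p\in Z$, let $F_p$ be the Milnor fiber of $\varphi\circ\pi$ at $p$. It is a smooth Stein surface, so it has no homology above degree $2$.

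Let $\psi$ be the complex of nearby cycles of $\varphi\circ\pi$, whose stalk cohomology at $p$ is $H^*(F_p,\Q)$. For a constructible set $A\subset Z$, put
$$\chi(A,\psi)=\int_A\chi(F_p)\,d\chi(p).$$
Nearby cycles commute with proper direct images. Hence $H^*(Z,\psi)=H^*(F,\Q)$ and $\chi(Z,\psi)=\chi(F)$. Likewise, if $Y\to Y'$ is a morphism of modifications and $Z_p$ is its fiber over $p$, then $\chi(Z_p,\psi)=\chi(F_p)$.
\end{rien}

\begin{rien}\label{model}{\bf The minimal model.}
The minimal model program holds for three-dimensional $\Q$-factorial dlt pairs which are projective and birational over the excellent scheme $\operatorname{Spec}\OO$ \cite[Theorem G]{B+}. We apply it to a log resolution of $X$ which is an isomorphism outside $\Sigma$. The result is a $\Q$-factorial modification $\pi:Y\to\operatorname{Spec}\OO$ such that, with $D=\pi^{-1}(X)_{\rm red}$,
$$(Y,D)\ \text{is dlt}\qquad\text{and}\qquad K_Y+D\ \text{is $\pi$-nef}.$$
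We fix this model. For the standard facts on dlt pairs, adjunction and cyclic covers, see \cite[Chapter 5]{KM} and \cite[Chapter 4]{Ko}. In particular, the components of $D$ are normal.

Let $E$ be a component of $D$ and $p\in E\cap Z$. The {\it index} $i_p$ of $E$ at $p$ is the least positive integer such that $i_pE$ has a local equation $\tau_p$. Adjoining $s=\tau_p^{1/i_p}$ and normalizing gives the {\it index one cover} $(Y',E')$ of the germ $(Y,E)$. It is unramified in codimension one and outside $E$, and $E'=\{s=0\}$.
\end{rien}

\begin{lemma}\label{local}
Let $p\in Z$.
\begin{enumerate}
\item If $p$ lies on two or more components of $D$, then $\chi(F_p)=0$.
\item If $p$ lies on only one component $E$, along which $\varphi\circ\pi$ has order $N$, then $\chi(F_p)\geq N/i_p$. For all but finitely many such $p$, both $Y'$ and $E'$ are smooth, and $F_p$ consists of $N/i_p$ contractible components.
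\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (2). Up to a unit, $\varphi\circ\pi=\tau_p^{N/i_p}$. So $F_p$ consists of $N/i_p$ copies of the Milnor fiber of $s$ on $Y'$. The pair $(Y',E')$ is plt, hence $E'$ is a normal surface with a quotient singularity, and $s$ is a smoothing of it. The Milnor fiber of a smoothing of a normal surface singularity is connected and has $b_1=0$ \cite{GS}. Its Euler characteristic is therefore at least $1$. The covers can be constructed Zariski locally, and a normal surface has finitely many singular points. Where the Cartier divisor $E'$ is smooth, so is $Y'$, and $s$ is a coordinate.

At a point on three components, $(Y,D)$ has simple normal crossings. At a point on two components $E_1,E_2$, take both index one covers. We obtain Cartier divisors $E_1',E_2'$ on a germ $Y'$. The surface $E'_1$ is normal, and the pair $(E_1',E_1'\cap E_2')$ is plt, because $p$ is not a log canonical center. So the scheme $E_1'\cap E_2'$ is a smooth curve. It follows that $Y'$ is smooth and that $E'_1+E'_2$ has normal crossings. In both cases, a finite unramified cover of $F_p$ is the Milnor fiber of a monomial in at least two variables. This proves (1).
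\end{proof}

\begin{lemma}\label{bmy}
If a component $E$ of $D$ is contained in $Z$, then $\chi(E,\psi)\geq0$.
\end{lemma}

\begin{proof}
By adjunction, $(K_Y+D)|_E=K_E+\Delta$, where $(E,\Delta)$ is a projective log canonical surface pair. This divisor is nef, so a multiple of it is effective by abundance for surfaces \cite{Fu}. Under these hypotheses, Langer's inequality \cite[Theorem 0.1]{La} states that
$$\int_E e_{\rm orb}(p)\,d\chi(p)\ \geq\ \tfrac13(K_E+\Delta)^2,$$
where $e_{\rm orb}(p)$ is the local orbifold Euler number of $(E,\Delta)$. The right-hand side is nonnegative.

We read $e_{\rm orb}(p)$ on the covers of Lemma \ref{local}. It is $0$ if $p$ lies on another component of $D$. Otherwise it is $1/(i_pd_p)$, where $d_p$ is the order of the local fundamental group of $E'$. Thus $\chi(F_p)\geq N e_{\rm orb}(p)$ for all $p\in E$, with equality outside a finite set. Integrating proves the lemma.
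\end{proof}

\begin{definition}
A {\it free curve} is a one-dimensional irreducible component $C$ of $Z$ which is contained in only one component $E$ of $D$.
\end{definition}

Let $i$ be the index of $E$ at a general point of $C$. Near such a point, the index one cover is smooth and its group $\mu_i$ fixes the preimage of $C$ pointwise. Removing finitely many points from $C$, we thus obtain an open set $C^\circ$ which meets no other component of $Z$ or of $D$, and along which
\begin{equation}\label{prod}
(Y,E)\ \cong\ \big((\C^2,\{s=0\})/\mu_i\big)\times C^\circ\qquad\text{locally}.
\end{equation}
We call {\it clusters} the connected components of $Z\setminus\bigcup C^\circ$, the union being taken over all free curves.

\begin{proposition}\label{cluster}
Every cluster $K$ satisfies $\chi(K,\psi)\geq0$.
\end{proposition}

\begin{proof}
The set $K$ is a union of components of $D$, of curves lying on two components of $D$, and of finitely many points. By Lemma \ref{local}, the points lying on several components of $D$ contribute nothing, and $\chi(F_p)\geq 0$ at every point. We conclude by Lemma \ref{bmy}.
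\end{proof}

\section{A Castelnuovo theorem}\label{pencil}

We now attach a pencil to each free curve and describe its special members. We then select the free curve on which the rest of the paper is based.

\begin{rien}\label{YC}{\bf The pencil of a free curve.}
The use of transversal divisors which follows is familiar from Mori's work on extremal neighborhoods \cite{Mo}. Let $C$ be a free curve, $E$ the component of $D$ containing it, and $\nu=\ord_E$. Take two distinct points $c,c'\in C^\circ$ and the slices $S,S'$ through them given by \eqref{prod}. For small $B$ these are disjoint Cartier divisors, closed in $\pi^{-1}(B)$, which meet $Z$ only at $c$ and $c'$. Let $g,g'\in\OO$ be equations of their images. Then
$$\operatorname{div}(g\circ\pi)=S+A,\qquad\operatorname{div}(g'\circ\pi)=S'+A',$$
with $A$ and $A'$ exceptional. As $A-A'$ has degree zero on every curve of $Z$, the negativity lemma \cite[3.39]{KM} gives $A=A'$. So the ideal $\bb=(g,g')$ becomes invertible on $Y$, and $Y$ maps to the normalized blow-up $Y_C$ of $\bb$. We also write $\pi$ for the map from $Y_C$ to $B$.

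The morphism $[g:g']:Y\to\PP^1$ has degree one on $C$. It contracts the other components of $Z$, since they miss $S$. Hence $C\cong\PP^1$, and we may identify $C$ with the fiber of $Y_C$ over $0$. We obtain a retraction
$$r_C:Z\to C$$
which contracts all the other components. Its fibers $Z_p$ are connected by Zariski's main theorem, and $Y\to Y_C$ is an isomorphism near $C^\circ$.

Every exceptional divisor of $Y_C$ contains $C$, so $E$ is the only one. Therefore
$$\bb\,\OO_{Y_C}=\OO_{Y_C}(-\nu(\bb)E),\qquad Y_C\setminus E\cong B\setminus\sigma,$$
where $\sigma=\pi(E)=\{g=g'=0\}$ is a branch of $\Sigma$.

Let $X_1=\{u=0\}$ be an irreducible component of $X$. Its strict transform in $Y_C$ does not contain $C$. As $u\circ\pi$ vanishes on $C$, we get $\nu(u)>0$. Moreover this strict transform is finite and bimeromorphic over the irreducible germ $X_1$, so it meets $C$ in exactly one point.
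\end{rien}

From now on, for $p\in C$, the symbols $F_p$, $i_p$ and $\tau_p$ refer to the germ $(Y_C,p)$. The general index $i$ divides $i_p$, and we put $a_p=i_p/i$. Let $U_p$ be the complement of $E$ in a small conical neighborhood of $p$ in $Y_C$. The next lemma adapts an argument of Mumford \cite{Mu}.

\begin{lemma}\label{mumford}
\begin{enumerate}
\item The winding number of $\tau_p$ is an isomorphism $H_1(U_p,\Z)\to\Z$.
\item At most two of the integers $a_p$ exceed $1$, and they are coprime.
\item $\nu(\bb)=i\prod_pa_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The winding number is surjective. Otherwise $\tau_p$ would have a nontrivial root on $U_p$, which would extend by normality and contradict the minimality of $i_p$.

Choose a nonempty finite set $P\subset C\setminus\{c\}$ containing $C\setminus C^\circ$, and small discs $D_p$ around its points. By \eqref{prod}, the space $Y_C\setminus E$ is homotopy equivalent to the union of
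$$U^\circ=\Big(C\setminus\bigcup_{p\in P}\operatorname{int}D_p\Big)\times\Sp^1$$
and of the $U_p$, $p\in P$, glued along the tori $T_p=\partial D_p\times\Sp^1$. This space is simply connected, being the complement of a curve in a ball of $\C^3$.

Let $\gamma$ be the circle factor and $c_p\subset T_p$ the boundary circles of a section. The winding number of $\tau_p$ along $\gamma$ is $a_p$. Call $\beta_p$ its winding number along $c_p$. By Mayer--Vietoris, $H_1(T_p)\to H_1(U_p)$ is onto. Hence $a_p$ and $\beta_p$ are coprime, and the kernel is generated by a multiple $k_pv_p$ of $v_p=a_pc_p-\beta_p\gamma$. Again by Mayer--Vietoris, the $|P|$ classes $k_pv_p$ generate $H_1(U^\circ)\cong\Z^{|P|}$. So $k_p=\pm1$, which proves (1), and the determinant of the $v_p$ gives
\begin{equation}\label{det}
\Big(\prod a_p\Big)\sum\frac{\beta_p}{a_p}=\pm1.
\end{equation}
In particular the $a_p$ are pairwise coprime.

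Kill $\gamma$ in $\pi_1(U^\circ)$, and map each $\pi_1(U_p)$ onto $\Z/a_p$ by the winding number. By van Kampen's theorem, $\pi_1(Y_C\setminus E)$ then surjects onto
$$\Big\langle\, c_p\ \Big|\ c_p^{a_p}=1,\ \prod c_p=1\,\Big\rangle.$$
This group is nontrivial if three of the $a_p$ exceed $1$. This proves (2).

Near $p\in P$, the function $g$ is a unit times $\tau_p^{\nu(\bb)/i_p}$. Its zero set $S$ meets the section of $U^\circ$ once, so the winding numbers of $g$ along the $c_p$ add up to $\pm1$. Thus $(\nu(\bb)/i)\sum\beta_p/a_p=\pm1$, and \eqref{det} gives (3).
\end{proof}

\begin{rien}\label{facts}{\bf The local Milnor fibers along $C$.}
Put $n=\nu(\varphi)/i$, and let $G_p$ be the Milnor fiber of $\tau_p$. If $p$ is not on the strict transform of $X$, then
\begin{equation}\label{copies}
F_p\ \text{is the disjoint union of $n/a_p$ copies of $G_p$}.
\end{equation}
For $p\in C^\circ$ we have $a_p=1$ and $G_p$ is contractible. So $\psi|_{C^\circ}$ is a local system of rank $n$ in degree $0$, and $H^2(\partial D_p,\psi)=0$ for a small disc $D_p$ around any point $p$. Mayer--Vietoris then gives
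\begin{equation}\label{b2}
b_2(F_p)\leq b_2(F)\qquad\text{for every }p\in C.
\end{equation}
\end{rien}

\begin{proposition}\label{choice}
Assume that $\chi(F)<0$, and let $X_1$ be an irreducible component of $X$. There is a free curve $C$ with the following properties, where $\infty$ denotes the point of $C\subset Y_C$ on the strict transform of $X_1$:
\begin{equation}\label{neg}
\chi(F_p)\geq0\ \text{ for all }p\neq\infty,\qquad n+\sum_{p\neq\infty}\big(\chi(F_p)-n\big)<0.
\end{equation}
\end{proposition}

\begin{proof}
We work on $Y$. The strict transform of $X_1$ meets $Z$ in a connected set $Z^1$, which misses all the $C^\circ$. For a free curve $C$, put
$$\infty_C=r_C(Z^1),\qquad W_C=r_C^{-1}(C\setminus\{\infty_C\}).$$
The set $W_C$ is open in $Z$, and $W_C\cup C$ is closed and connected. We shall repeatedly use that $r_C$ is constant on every connected algebraic subset of $Z$ which does not contain $C$.

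Consider one of the following two situations:
\begin{itemize}
\item $A=Z$, and $K$ is the cluster containing $Z^1$.
\item $A=Z_p$ for a free curve $C$ and a point $p\in C\setminus C^\circ$ other than $\infty_C$, and $K$ is the cluster containing $p$.
\end{itemize}
In both, $K\subset A$.

\vskip.05in\noindent
{\bf Claim.} $A$ is the disjoint union of $K$ and of the sets $W_{C'}$, where $C'$ runs through the free curves which lie in $A$ and meet $K$.
\vskip.05in

For such a curve, $r_{C'}(K)=\infty_{C'}$. This is clear in the first situation. In the second, $r_{C'}$ is constant on $K\cup C\cup Z_{\infty_C}$, which contains $Z^1$. It also follows there that $W_{C'}\cup C'$ does not contain $C$, so it lies in $Z_p$. Thus, in both situations, $W_{C'}\subset A\setminus K$.

If $C''$ is another such curve, then $r_{C''}(C')=r_{C''}(K)=\infty_{C''}$. So $W_{C''}\cup C''$ does not contain $C'$, and $r_{C'}$ maps it to $\infty_{C'}$. This proves disjointness. The union is closed, because $\infty_{C'}\in K$. It is open in $A$, because near $K$ the set $Z$ consists of $K$ and of the free curves meeting $K$. As $A$ is connected, the Claim follows.

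By the Claim and Proposition \ref{cluster}, if $\chi(A,\psi)<0$, then $\chi(W_{C'},\psi)<0$ for some $W_{C'}\subset A$. Taking $A=Z$, we find a free curve $C$ with $\chi(W_C,\psi)<0$. Choose one for which $W_C$ is minimal under inclusion. Then $\chi(Z_p,\psi)\geq0$ for every $p\neq\infty_C$, the case $p\in C^\circ$ being obvious. Passing to $Y_C$ by \ref{psi}, we obtain \eqref{neg}.
\end{proof}

\begin{theorem}\label{cast}
If $\chi(F)<0$, there is a pencil of surface germs, whose base locus is a branch of $\Sigma$, such that the Milnor fiber of $\varphi$ restricted to a general member is a disjoint union of discs.
\end{theorem}

\begin{proof}
By Proposition \ref{choice} there is a free curve $C$. Take the pencil spanned by $g$ and $g'$. The strict transform of a general member is a fiber of $[g:g']$, and meets $Z$ at a single point of $C^\circ$. On the smooth cover in \eqref{prod} it is a smooth surface transverse to $\{s=0\}$, and $\varphi$ is a unit times a power of $s$.
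\end{proof}

\section{The multiplicity and the second Betti number}\label{secmult}

In this section we use the monodromy to find arcs of small order. An {\it arc} through a point $p$ is a holomorphic germ from $(\C,0)$ sending $0$ to $p$.

\begin{lemma}\label{lef}
Let $(V,p)$ be a normal threefold germ and $\tau$ a function vanishing at $p$. Assume that $V\setminus\{\tau=0\}$ is smooth and that the winding number of $\tau$ identifies its first integral homology group with $\Z$. Let $G$ be the Milnor fiber of $\tau$, and $o$ the least order of $\tau$ along an arc through $p$.
\begin{enumerate}
\item If $\chi(G)\geq0$, then $b_2(G)\geq o-1$.
\item If $\chi(G)=0$, then $b_2(G)\geq o$.
\end{enumerate}
In particular, if $\chi(G)\geq0$ and $b_2(G)=0$, then $\chi(G)=1$ and $o=1$.
\end{lemma}

\begin{proof}
Let $T$ be the monodromy and $\Delta_j(\lambda)$ its characteristic polynomial on $H^j(G,\Q)$. The fiber $G$ is connected, and the Wang sequence shows that $T-1$ is onto on $H_1(G,\Z)$. So $\Delta_1(1)=\pm1$.

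Take a log resolution of $\tau$. Let $S_d$ be the set of points over $p$ at which the divisor of $\tau$ has a single component, of multiplicity $d$. By A'Campo's formula \cite{AC}, the Lefschetz number of $T^k$ is $\sum_{d\mid k}d\,\chi(S_d)$. A point of $S_d$ gives an arc of order $d$. Hence these numbers vanish for $0<k<o$.

The polynomials
$$P(\lambda)=(\lambda-1)\Delta_2(\lambda),\qquad Q(\lambda)=\lambda^{\chi(G)}\Delta_1(\lambda)$$
are monic of degree $b_2(G)+1$, and their roots have the same $k$-th power sums for $0<k<o$. By Newton's identities,
$$\deg(P-Q)\leq b_2(G)+1-o.$$
Since $P(1)-Q(1)=\pm1$, the difference is nonzero, which proves (1). If $\chi(G)=0$, then $P(0)$ and $Q(0)$ are both $\pm1$, so $P(0)-Q(0)$ is even. Then $P-Q$ is not constant, which proves (2).
\end{proof}

By Lemma \ref{mumford}, Lemma \ref{lef} applies to each $\tau_p$. We denote the corresponding least order by $o_p$. The lemma also applies to an irreducible germ $f$ on $\C^3$, with $o=m$.

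\begin{lemma}\label{cusp}
Let $C$ be given by Proposition \ref{choice}. Assume that the strict transform of $X$ meets $C$ only at $\infty$, and that $\chi(G_p)\neq0$ for all $p\neq\infty$.
\begin{enumerate}
\item There are points $p,q\neq\infty$ such that $a=a_p$ and $b=a_q$ are coprime, $2\leq a<b$, and $\nu(\bb)=iab$.
\item At each point of $E$, the ideal $\bb\,\OO_{Y_C}$ is the $a$-th or the $b$-th power of a principal ideal. It is $(\tau_p^b)$ at $p$ and $(\tau_q^a)$ at $q$.
\item If $u$ is an irreducible factor of $\varphi$, then $\nu(u)$ is a positive multiple of $iab$, and $u$ has multiplicity at least $\nu(u)/(ib)\geq a$ at every point of $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{copies} and \eqref{neg}, we have $\chi(F_p)\geq n/a_p$ for all $p\neq\infty$, and so $\sum_{p\neq\infty}(1-1/a_p)>1$. At least two terms are nonzero, and (1) follows from Lemma \ref{mumford}. Near any $p'\in C$ the ideal is generated by $\tau_{p'}^{ab/a_{p'}}$, which gives (2) for small $B$.

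The divisor of $u\circ\pi$ is $\nu(u)E$ near $p$ and near $q$. Hence $ia$ and $ib$ divide $\nu(u)$, and $u\circ\pi$ is a section of $(\bb\,\OO_{Y_C})^{\nu(u)/(iab)}$. By (2), the order of $\bb$ along any arc through a point of $\sigma$ is at least $a$. This gives (3).
\end{proof}

\begin{theorem}\label{mult}
Let $f:(\C^3,0)\to(\C,0)$ be irreducible, with $m'<m$. Then $b_2(F_t)\geq\max\{m-m',\,m/2\}$.
\end{theorem}

\begin{proof}
Since $m>m'\geq1$, the conclusion holds whenever $b_2(F_t)\geq m-1$. By Lemma \ref{lef}, we may therefore assume that $\chi(F_t)<0$. Apply Proposition \ref{choice} to $\varphi=f$. For $p\neq\infty$, \eqref{copies} and \eqref{b2} give
$$b_2(F_t)\geq\frac n{a_p}\,b_2(G_p).$$
An arc through $p$ along which $\tau_p$ has order $o_p$ projects to an arc through $0$, whence
$$m\leq\frac n{a_p}\,o_p.$$

If $\chi(G_p)=0$ for some $p\neq\infty$, Lemma \ref{lef} (2) gives $b_2(F_t)\geq m$. Otherwise Lemma \ref{cusp} applies and shows that $m'\geq n/b$. Using the point $q$ and Lemma \ref{lef} (1), we obtain
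$$b_2(F_t)\ \geq\ \frac nb\,(o_q-1)\ \geq\ m-\frac nb\ \geq\ m-m'.$$
Finally, $m>m'\geq n/b$ forces $o_q\geq2$. So $b_2(F_t)\geq no_q/(2b)\geq m/2$.
\end{proof}

\begin{remark}\label{sharp}
Let $f=x^\alpha-(xz+y^2)^\beta$, where $\alpha,\beta$ are coprime, $\beta\geq2$ and $\alpha>2\beta$. This germ is irreducible, its zero set being the image of $\{y^2=s^\alpha-s^\beta z\}$ under $x=s^\beta$. Its singular locus is the $z$-axis, $m=2\beta$ and $m'=\beta$.

Since $f$ is weighted homogeneous, $F_t$ has the homotopy type of $\{f=1\}$. The functions $x$ and $v=xz+y^2$ map this surface onto the curve $R=\{x^\alpha-v^\beta=1\}$. The map is a trivial $\C$-bundle over $x\neq0$, and the remaining $\beta$ fibers are pairs of disjoint reduced lines. So $b_1(F_t)=b_1(R)$ and $\chi(F_t)=\chi(R)+\beta$. Thus $b_2(F_t)=\beta=m-m'=m/2$.
\end{remark}

\section{A topological characterization of equisingular germs}\label{secmain}

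\begin{theorem}\label{main}
For an irreducible germ $f:(\C^3,0)\to(\C,0)$, the following are equivalent:
\begin{itemize}
\item[(i)] $f$ is equisingular.
\item[(ii)] $b_2(F_t)=0$.
\item[(iii)] The fundamental group of $L_t$ is free.
\end{itemize}
\end{theorem}

The main implication is (ii) $\Rightarrow$ (i). Lemma \ref{recog} gives a criterion for $Y_C$ to be a weighted blow-up. Lemma \ref{first} verifies it for $f$, and Lemma \ref{next} verifies it for the germs which appear after blowing up. Lemma \ref{step} shows that the hypotheses pass from one step to the next.

\begin{lemma}\label{recog}
Let $C$ be a free curve for a germ $\varphi$. Let $(w,x_1,x_2)$ be coordinates such that $\bb$ has finite order $a$ along the $w$-axis. Assume that each line parallel to this axis, viewed as an arc through a point of $\sigma\setminus\{0\}$, lifts to an arc through a point at which $\bb\,\OO_{Y_C}$ is the $a$-th power of a principal ideal.

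Then, after a change $w\mapsto w-w_0(x_1,x_2)$, we have $\sigma=\{w=h=0\}$ with $h\in\C\{x_1,x_2\}$ irreducible, and $Y_C$ is the normalized blow-up of $(w^k,h^r)$. Here $r$ and $k$ are coprime, and
$$k\leq a,\qquad \nu(w)=r,\qquad\nu(h)=k,\qquad\nu(\bb)=ar.$$
\end{lemma}

\begin{proof}
By Weierstrass preparation and a change of $w$, we may assume that one of the two generators of $\bb$ is
$$g=w^a+c_{a-2}(x)w^{a-2}+\dots+c_0(x).$$
On each of the given lines, $\bb$ has order at least $a$ at the point of $\sigma$. So $g$ restricts to an $a$-th power, which must be $w^a$. Hence $\sigma=\{w=h=0\}$ with $h$ irreducible, and $\bb\subset(w^a,h)$.

Expand both generators $g,g'$ as series $\sum c_j(x)w^j$. Let $r/k$, in lowest terms, be the least of the numbers $\ord_h(c_j)/(a-j)$ with $j<a$. It is positive, and it is finite because $g$ and $g'$ are coprime. Clearly $k\leq a$. Define a valuation by
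$$\omega\Big(\sum c_jw^j\Big)=\min_j\big(rj+k\ord_hc_j\big).$$
Then $\omega(\bb)=\omega(g)=ar$. Let $\kappa$ be the residue field of the two-dimensional regular local ring $\OO_{(w,h)}$. The graded ring of $\omega$ on this ring is $\kappa[w,h]$, and the residue field of $\omega$ is $\kappa(w^k/h^r)$.

Let $Y_\omega$ be the normalized blow-up of $(w^k,h^r)$. Its fibers have dimension at most one, and over $\sigma\setminus\{0\}$ it is a weighted blow-up. So it has a single exceptional divisor $E_\omega$, whose valuation is $\omega$. It suffices to prove that $\omega=\nu$. Indeed, $-E_\omega$ and $-E$ are relatively ample, so both modifications are then $\operatorname{Proj}\bigoplus_{d\geq0}\{u\in\OO:\nu(u)\geq d\}$.

Suppose that $\omega\neq\nu$. Then the center of $\omega$ on $Y_C$ is a curve $\Theta$ dominating $\sigma$. The residue of $g'/g$ is algebraic over $\kappa$, so it lies in $\kappa$. Let $P\in\kappa[w,h]$ be the initial form of $g$. The part of degree $ar$ of $g'$ is a scalar multiple of $P$, so $P\neq w^a$ by the choice of $r/k$. Since $P$ is monic in $w$ and has no term in $w^{a-1}$, it has an irreducible factor $Q$ of multiplicity $j$ with $0<j<a$.

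Let $\Theta_0$ be the intersection of $E_\omega$ with the strict transform of $\{h=0\}$, over $\sigma\setminus\{0\}$. As $P(w,0)=w^a$, the ideal $\bb\,\OO_{Y_\omega}$ is invertible along $\Theta_0$. So the map $Y_\omega\dashrightarrow Y_C$ is defined there, and it sends $\Theta_0$ onto a dense subset of $\Theta$. The given lines lie in $\{h=0\}$, so their lifts to $Y_\omega$ pass through $\Theta_0$. By hypothesis, $\bb\,\OO_{Y_C}$ is therefore the $a$-th power of a principal ideal at the generic point of $\Theta$.

Now consider the valuation
$$u\longmapsto\big(\omega(u),\ \ord_Q(\operatorname{in}_\omega u)\big)$$
with values in the lexicographically ordered group $\Z^2$. Its center on $Y_C$ is contained in $\Theta$ and dominates $\sigma$, so it is $\Theta$. Its value on $\bb$ must then be divisible by $a$. But this value is $(ar,j)$, a contradiction.
\end{proof}

\begin{rien}\label{adm}{\bf The germs of the induction.}
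We consider germs written, in coordinates $(w,v,z)$, as
\begin{equation}\label{form}
\varphi=v^Nu,\qquad u\text{ irreducible},\qquad l=\ord u(w,0,0)<\infty,\qquad l\mid N.
\end{equation}
Suppose that $N>0$. Let $\Gamma$ be the $w$-axis and $\Gamma^*$ a small punctured disc in it. Along $\Gamma^*$, the germ $\varphi$ has the form $v^Nw^l$ up to a unit. So the part of the Milnor fiber near $\Gamma^*$ has the homotopy type of $l$ circles, and $H^1(\Gamma^*,\psi)=\Q^l$.

We call $\varphi$ {\it admissible} if $N>0$, $b_2(F)=0$, and the restriction map
$$H^1(F,\Q)\longrightarrow H^1(\Gamma^*,\psi)$$
is onto.

For $N\geq0$, a {\it good blow-up} of $\varphi$ is the weighted blow-up of $\{w=v=0\}$ with coprime weights $r,k$ for $w,v$, subject to two conditions: $k\geq2$, and the strict transform of $\{u=0\}$ meets the fiber $C$ over $0$ in a single point $\infty$, which is not one of the two torus-fixed points of $C$.
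\end{rien}

\begin{lemma}\label{first}
Let $f$ be irreducible with $m\geq2$ and $b_2(F_t)=0$. In suitable coordinates, $\varphi=u=f$ has a good blow-up.
\end{lemma}

\begin{proof}
Lemma \ref{lef} shows that $\chi(F_t)<0$. Take $C$ as in Proposition \ref{choice}. By \eqref{b2} and Lemma \ref{lef}, we have $\chi(G_{p})=1$ and $o_{p}=1$ for all $p\neq\infty$. Let $p,q,a,b$ be given by Lemma \ref{cusp}. There is then an arc through $q$ along which $\bb$ has order $a$, and an arc through $p$ along which it has order $b$.

By Lemma \ref{cusp} (2), no arc through $0$ gives an order smaller than $a$. So $\bb$ has order $a$ along a general line, which we take as the $w$-axis. Along the parallel lines through points of $\sigma$, the order of $\bb$ is at most $a$. As $a<b$, Lemma \ref{cusp} (2) shows that the hypothesis of Lemma \ref{recog} holds. From $ar=\nu(\bb)=iab$ we get $r=ib$.

The ideals $\bb^k$ and $(w^k,h^r)^a$ agree on $Y_C$. Along the arc through $p$, this gives
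$$kb=a\min\{k\ord w,\ ib\ord h\}.$$
Since $a$ does not divide $b$, the minimum is the second term, and $k=ai\ord h$. But $k\leq a$, so $k=a$ and $i=\ord h=1$. Hence $h$ is smooth, and we can complete $w$ and $v=h$ to coordinates $(w,v,z)$.

Thus $Y_C$ is a weighted blow-up with $k=a\geq2$. The divisor $E$ is Cartier along $C$ except at the torus-fixed points. These points are therefore $p$ and $q$, which differ from $\infty$.
\end{proof}

\begin{lemma}\label{next}
An admissible germ with $l\geq2$ has a good blow-up, after a change $w\mapsto w-w_0(v,z)$.
\end{lemma}

\begin{proof}
The fiber $F$ is connected, $b_1(F)\geq l\geq2$ and $b_2(F)=0$. So $\chi(F)<0$. Apply Proposition \ref{choice} with $X_1=\{u=0\}$, and let $p_0\in C$ be the point on the strict transform of $\{v=0\}$. By \eqref{b2} and Lemma \ref{lef}, $\chi(G_p)=1$ for $p\neq p_0,\infty$. If $p_0=\infty$, Lemma \ref{cusp} (3) would show that the coordinate $v$ has multiplicity at least $2$. Hence $p_0\neq\infty$.

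The axis $\Gamma$ is not contained in $\Sigma$, and its strict transform passes through $p_0$. So the surjection in \ref{adm} factors through $H^1(F_{p_0},\Q)$, and $b_1(F_{p_0})\geq l$. Since $b_2(F_{p_0})=0$ and $\chi(F_{p_0})\geq0$, the number $n_0$ of connected components of $F_{p_0}$ is at least $l$.

The winding number of $\varphi\circ\pi$ along any small loop near $p_0$ is divisible by $n_0$. By normality, $\varphi\circ\pi$ is an $n_0$-th power at $p_0$. It has order $N$ along the strict transform of $\{v=0\}$, so $n_0$ divides $N$. Consequently $u\circ\pi=\theta^{n_0}$ for some holomorphic germ $\theta$ at $p_0$. Restricting to $\Gamma$ gives $l=n_0\ord_\Gamma\theta$, and so $\ord_\Gamma\theta=1$. As $\theta$ vanishes only on $E$, it is a unit times a power of $\tau_{p_0}$. We conclude that $\ord_\Gamma\tau_{p_0}=1$.

Put $a=\nu(\bb)/i_{p_0}$. Near $p_0$ we have $\bb\,\OO_{Y_C}=(\tau_{p_0}^a)$, so $\bb$ has order $a$ along $\Gamma$. By \ref{YC}, $\sigma$ lies in $\{v=0\}$. So do the lines parallel to $\Gamma$ through points of $\sigma$, whose lifts therefore pass near $p_0$. Lemma \ref{recog} applies with $h=v$, and $Y_C$ is a weighted blow-up of $\{w=v=0\}$.

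The point $p_0$ is one of the torus-fixed points. The second inequality of \eqref{neg} reads
$$\chi(F_{p_0})-n\sum_{p\neq p_0,\infty}\Big(1-\frac1{a_p}\Big)<0.$$
Hence $a_p\geq2$ for some $p\neq p_0,\infty$. This point must be the other torus-fixed point, at which the index of $E$ is $k$. So $k\geq2$ and $\infty$ is not torus-fixed.
\end{proof}

\begin{lemma}\label{step}
Let $\varphi$ be as in \eqref{form}. Assume either that $\varphi$ is admissible, or that $N=0$ and $b_2(F)=0$. If $\pi$ is a good blow-up, then the germ of $\varphi\circ\pi$ at $\infty$ is admissible in coordinates $(w',v',z)$, with $l'=l/k$.
\end{lemma}

\begin{proof}
At $z=0$, the weighted initial form of $u$ is nonzero and vanishes on $C$ only at $\infty$. It is therefore a constant times $(w^k-\lambda v^r)^{l'}$, where $\lambda\neq0$ and $l=kl'$. The blown-up space is smooth at $\infty$. Choose coordinates $(w',v',z)$ there with $E=\{v'=0\}$, so that $C$ is the $w'$-axis. Then
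$$\varphi\circ\pi=v'^{N'}u',\qquad N'=kN+krl'.$$
The germ $u'$ defines the strict transform of $\{u=0\}$, so it is irreducible. It has order $l'$ along $C$, and $l'$ divides $N'$.

Cut $C$ along a small circle $S_\infty$ around $\infty$ into two closed discs $D_\infty$ and $C_1$. We have the exact sequence
\begin{multline*}
H^1(F_\infty)\oplus H^1(C_1,\psi)\longrightarrow H^1(S_\infty,\psi)\longrightarrow H^2(F)\\
\longrightarrow H^2(F_\infty)\oplus H^2(C_1,\psi)\longrightarrow0.
\end{multline*}
As $H^2(F)=0$, we get $b_2(F_\infty)=0$, and the first map is onto. We must show that its restriction to $H^1(F_\infty)$ is already onto.

Near each point of $C_1$, the function $\varphi\circ\pi$ is a unit times a monomial in an orbifold chart. It is thus locally a product with the $z$-line. So $H^*(C_1,\psi)$ is the cohomology of the part $R$ of the curve $\{\varphi=t,\ z=0\}$ lying near $C_1$. This is a compact oriented surface. Its boundary consists of $l'$ {\it outer} circles over $S_\infty$ and, if $N>0$, of $l$ {\it inner} circles over a circle of $\Gamma^*$.

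On a simply connected neighborhood of $C_1$, the quotient of $u$ by $(w^k-\lambda v^r)^{l'}$ is a unit. Hence $\varphi\circ\pi=\theta^{l'}$ there, where $\theta$ is a unit times $v^{N/l'}(w^k-\lambda v^r)$. The $l'$ values of $\theta$ split $R$ into $l'$ disjoint surfaces, each having exactly one outer circle. So every outer circle is homologous in $R$ to a combination of inner circles. In other words, a class of $H^1(C_1,\psi)$ which vanishes on the inner circles restricts to zero on $S_\infty$.

If $N=0$, there are no inner circles and we are done. If $N>0$, let $\xi\in H^1(C_1,\psi)$. By admissibility, some $\eta\in H^1(F)$ agrees with $\xi$ on the inner circles. Then $\xi$ and $\eta$ have the same restriction to $S_\infty$, and that of $\eta$ comes from $H^1(F_\infty)$. This proves the surjectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(ii) $\Rightarrow$ (i). We may assume that $m\geq2$. Lemma \ref{first} provides coordinates $(w,v,z)$ and a good blow-up of the $z$-axis. We then apply Lemmas \ref{step} and \ref{next} alternately. The integer $l$ decreases at each step, so we reach $l=1$ after finitely many good blow-ups.

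The coordinate $z$ is never changed. After the first step, each center is a smooth curve on which $z$ is a coordinate. It lies in the previous exceptional divisor, away from the torus-fixed curves. Thus the sequence restricts, on each plane $\{z=z_0\}$ with $z_0$ small, to a sequence of weighted blow-ups of points whose weights do not depend on $z_0$.

The final strict transform of $\{f=0\}$ meets the fiber over $0$ in one point, where $l=1$. So in each plane $\{z=z_0\}$ the strict transform of $\{f_{z_0}=0\}$ is a single smooth branch. It is transverse to the last exceptional curve, at a point which is not torus-fixed. Therefore $f_{z_0}$ defines a branch at $(0,0)$ whose resolution graph does not depend on $z_0$, and its Milnor number is constant.

\vskip.05in
(i) $\Rightarrow$ (iii). Let $\mu$ be the common Milnor number of the $f_z$. By conservation of the Milnor number, $f_z$ has no critical point other than $(0,0)$ in a fixed Milnor ball of $f_0$, for $z$ small. We compute $F_t$ in the product of this ball with a small disc. Then $z$ is a trivial fibration of $F_t$ over the disc, and its fiber is the Milnor fiber of $f_0$. So $F_t$ is a $4$-ball with $\mu$ handles of index one, and $L_t$ is the connected sum of $\mu$ copies of $\Sp^1\times\Sp^2$.

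\vskip.05in
(iii) $\Rightarrow$ (ii). The manifold $L_t$ is a closed connected oriented graph manifold \cite{MP}. If its fundamental group is free, its prime decomposition shows that it is $\Sp^3$ or a connected sum of copies of $\Sp^1\times\Sp^2$. The Milnor fiber is a Stein filling of $L_t$. By a theorem of Eliashberg (\cite{El}, see also \cite[Chapter 16]{CE}), every Stein filling of such a manifold is diffeomorphic to a $4$-ball with handles of index one. Hence $b_2(F_t)=0$.
\end{proof}

\begin{remark}\label{red}
Irreducibility cannot be omitted. For $f=x(xz+y^k)$ with $k\geq2$, the surface $\{f=1\}$ is $\C^*\times\C$. So $b_2(F_t)=0$ and $\pi_1(L_t)=\Z$, whereas $m=3$ and $m'=2$. Adding the square of a fourth variable gives an irreducible germ on $\C^4$ which is not equisingular, and whose top Betti number vanishes by the Thom--Sebastiani theorem.

We do not classify the reducible germs with $b_2(F_t)=0$. For such a germ, $b_1(F_t)\geq1$. So either $F_t$ has the rational homology of a circle, or $\chi(F_t)<0$ and Theorem \ref{cast} applies.
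\end{remark}

\end{document}
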